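\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem*{lemA}{Lemma A}
\newtheorem*{lemB}{Lemma B}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\q}{\mathfrak q}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fv}{\mathfrak v}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\title{\bf Geometric Anosov flows with smooth distributions in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
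\maketitle

\noindent{\bf Abstract}--{\it We determine, in all dimensions, the Anosov flows with $C^\infty$ splitting that admit a smooth invariant pseudo-Riemannian metric. Up to finite covers and a special time change, they are the suspensions of nilmanifold automorphisms, the geodesic flows of rank one locally symmetric spaces, and an explicit family of torus extensions of real hyperbolic geodesic flows. The last family begins in dimension seven, and it contains flows that no smooth time change makes algebraic.}

\medskip
\noindent 1. Introduction\\
2. Preliminaries\\
3. Homogeneity\\
4. Reduction to two cases\\
5. The fibration\\
6. Proof of Theorems 1 and 2\\
7. The case of dimension seven\\
Appendix

\section{Introduction}

Throughout, $\phi_t$ is a $C^\infty$ Anosov flow with generator $X$ on a closed connected manifold $M$. We write
$$TM=\R X\oplus E^+\oplus E^-,$$
where $E^+$ is the strong unstable bundle and $E^-$ the strong stable one. The flow has {\it smooth distributions} when both are $C^\infty$. The $1$-form $\lambda$ with kernel $E^+\oplus E^-$ and $\lambda(X)=1$ is then smooth. Following Fang {\bf [F1]}, we call $\phi_t$ {\it geometric} when it has a $C^\infty$ invariant pseudo-Riemannian metric. Its {\it canonical perturbations} are the flows of the fields $X/(1+\alpha(X))$, with $\alpha$ a smooth closed $1$-form and $1+\alpha(X)>0$.

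Anosov flows with smooth distributions were classified by Ghys {\bf [Gh]} in dimension three, and by Benoist, Foulon and Labourie {\bf [BFL2]} in the contact case. Benoist and Labourie {\bf [BL]} treated transitive Anosov diffeomorphisms with smooth distributions and an invariant connection. For geometric flows, these works settle the cases in which $d\lambda$ vanishes or has maximal rank. Fang {\bf [F1]} proved that nothing else occurs in dimension five. He left open the dimensions from seven on, where Tomter's algebraic flows of mixed type {\bf [To]} appear. The results that we know in those dimensions need further hypotheses, such as uniform quasiconformality {\bf [F2]}. Here we give the classification in every dimension.

We first describe the models. Let $\HH$ be a rank one symmetric space of non-compact type, with maximal sectional curvature $-1$. Let $B$ be the universal cover of $T^1\HH$, and $g_t$ the geodesic flow on $B$. Let $S$ be the connected group of transformations of $B$ covering ${\rm Isom}^0(\HH)$. So $S={\rm Isom}^0(\HH)$ if $\dim\HH\geq3$, and $S=\wt{SL(2,\R)}$ for the hyperbolic plane. Denote by $\wt S$ its universal cover and by $\s$ its Lie algebra. Fix $b_0\in B$, and let $L_0\in\s$ be such that $\exp(-tL_0/2)$ is the transvection taking $b_0$ to $g_tb_0$. Let $\s^0$ be the centralizer of $L_0$.

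If $\Lambda\subset S$ is a cocompact lattice acting freely on $B$, we call the flow $g_t$ on $\Lambda\backslash B$ a {\it locally symmetric geodesic flow}. Up to finite covers, it is the geodesic flow of a closed manifold covered by $\HH$.

\begin{definition}
Suppose that $\HH$ is real hyperbolic. Let $\theta$ be an action of $\Lambda$ by affine maps on a torus $V/\Delta$ of positive dimension, with linear part $\dot\theta:\Lambda\to GL(V)$. Let $\sigma:\wt S\to GL(V)$ be a continuous representation. For $\wt\gamma\in\wt S$ lying over $\gamma\in\Lambda$, put $\rho(\wt\gamma)=\sigma(\wt\gamma)^{-1}\dot\theta(\gamma)$. The flow $(b,v)\mapsto(g_tb,v)$ on $\Lambda\backslash(B\times V/\Delta)$ is a {\it twisted Tomter flow} if the following conditions hold.
\begin{itemize}
\item[(T1)] The eigenvalues of $\sigma(L_0)$ are odd integers, and $\rho$ commutes with $\sigma$.
\item[(T2)] There is $\kappa<\frac12$ such that, for every compact $K\subset B$, we have $\|\rho(\wt\gamma)\|\leq C_Ke^{\kappa|t|}$ whenever $g_tK$ meets $\gamma K$.
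\item[(T3)] Some symplectic form $\omega_V$ on $V$ is invariant under $\sigma(\s^0)$ and $\rho$.
\end{itemize}
\end{definition}

\begin{theorem}
Let $\phi_t$ be a geometric Anosov flow with $C^\infty$ distributions on a closed manifold of any dimension. After a constant rescaling of time, a finite cover of $\phi_t$ is $C^\infty$ conjugate to one of the following:
\begin{itemize}
\item[(i)] the suspension of a hyperbolic automorphism of a nilmanifold which preserves a non-degenerate left-invariant $2$-form;
\item[(ii)] a canonical perturbation of a locally symmetric geodesic flow;
\item[(iii)] a canonical perturbation of a twisted Tomter flow.
\end{itemize}
Conversely, all these are geometric Anosov flows with $C^\infty$ distributions.
\end{theorem}

A geometric flow preserves a connection and a volume, and so it is topologically transitive. Most of the proof uses only the connection and transitivity.

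\begin{theorem}
Let $\phi_t$ be a topologically transitive Anosov flow with $C^\infty$ distributions which preserves a $C^\infty$ linear connection. After a constant rescaling of time and passage to a finite cover, one of the following holds:
\begin{itemize}
\item[(i)] $\phi_t$ is $C^\infty$ conjugate to the suspension of a hyperbolic automorphism of a nilmanifold;
\item[(ii)] $\phi_t$ is $C^\infty$ conjugate to a canonical perturbation of a locally symmetric geodesic flow;
\item[(iii)] there is a smooth fibration $M\to\Lambda\backslash B$, with $\HH$ real hyperbolic, which sends a smooth time change of $\phi_t$ onto $g_t$. Its fibres are tori of even dimension at least four.
\end{itemize}
In particular, (i) holds if $\dim M$ is even, and (i) or (ii) holds if $\dim M\leq6$.
\end{theorem}

For algebraic Anosov flows, that is, flows induced by a one-parameter subgroup on a space $\Gamma\backslash G/K$ with $K$ compact, a division into three types goes back to Tomter {\bf [To]}; see also {\bf [BM]}. In contrast with the earlier classifications, our list is not limited to time changes of algebraic flows.

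\begin{theorem}
(i) Up to finite covers, a seven dimensional twisted Tomter flow has $\HH=\HH^2$, $V=M_2(\R)$ and $\dot\theta(\gamma)x=\bar\gamma\,x\,r(\gamma)^{-1}$. Here $\bar\gamma$ is the image of $\gamma$ in $SL(2,\R)$, and $r:\Lambda\to SL(2,\R)$ is a homomorphism.

(ii) There is a seven dimensional geometric Anosov flow with real analytic distributions, no finite cover of which is $C^1$ orbit equivalent to an algebraic flow.
\end{theorem}

The example is a modification of Tomter's quaternionic one. Anosov flows on torus bundles are also studied in {\bf [BBGR]} and {\bf [Z]}. The latter paper constructs non-algebraic ones over a non-algebraic base.

We do not use the classification theorems quoted above, but several ideas come from {\bf [BFL1]}, {\bf [BFL2]} and {\bf [BL]}. These are the use of Gromov's open-dense orbit theorem, continuation and completeness along stable and unstable leaves, the algebraicity of the isotropy group, and the study of fixed points of loxodromic deck transformations. Two further arguments let us handle a $d\lambda$ of arbitrary rank. Lemma \ref{span} gives homogeneity of the whole universal cover before any structure theory is done. In Subsection 5.2, the finiteness of the set of closed orbits of bounded period splits the fundamental group into a lattice of $S$ and a nilpotent group.

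\section{Preliminaries}
\subsection{Some generalities}

We use the following standard facts about a transitive Anosov flow (see {\bf [FH]}). Closed orbits are dense, and so is each weak stable or weak unstable leaf. Only finitely many closed orbits have period below a given bound. Every ergodic invariant probability is a weak limit of probabilities carried by closed orbits. Smooth time changes are again Anosov.

Three elementary facts are taken from {\bf [F1]}. An Anosov flow with smooth distributions is geometric if and only if it preserves a smooth $2$-form $\omega$ with kernel $\R X$ (Lemma 2.1.1 there). Its canonical perturbations are then geometric, with smooth distributions (Lemma 2.1.2). A non-trivial deck transformation which preserves a lifted weak stable or weak unstable leaf preserves an orbit in that leaf (proof of Lemma 4.3.1).

Besides the basic theory of algebraic groups {\bf [Bo]}, we need the following.
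\begin{itemize}
\item[(Z1)] The Zariski closure of a subsemigroup is a group. Hence, if $\delta$ lies in a Zariski open set and $\gamma$ is arbitrary, $\gamma^k\delta$ lies in this set for infinitely many $k>0$.
\item[(Z2)] A connected real algebraic group is the semidirect product of its unipotent radical and a reductive {\it Levi subgroup}. The latter can be chosen to contain any given real semisimple element {\bf [Mo]}.
\item[(Z3)] An element of a real semisimple group is {\it loxodromic} if no restricted root vanishes on the logarithm of its hyperbolic part. Every Zariski dense subsemigroup contains such an element $\gamma$. Moreover, $\gamma^k\delta$ is loxodromic for all large $k$, provided that $\delta$ sends the attracting flag of $\gamma$ to a flag opposite to the repelling one. This is a non-empty Zariski open condition on $\delta$. See {\bf [BL]}, {\bf [Pr]}, {\bf [BQ]}.
\end{itemize}

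\subsection{The twisted Tomter flows}

The element $L_0$ is the neutral element of an $\mathfrak{sl}_2$-triple of $\s$. Its non-zero eigenvalues on $\s$ are $\pm2$ if $\HH$ is real hyperbolic, and $\pm2,\pm4$ otherwise. For an $\s$-module $V$, let $V_k$ be the eigenspace of $L_0$ of weight $k$. Let $V^+$ and $V^-$ be the sums of those of positive and of negative weight. Since $B$ is simply connected, the stabilizer of $b_0$ in $\wt S$ is connected. Its Lie algebra $\mathfrak m$ satisfies $\s^0=\mathfrak m\oplus\R L_0$.

\begin{lemma}\label{model}
Assume (T1). The vertical subspaces $\sigma(s)V^\pm$ over the points $sb_0$ define analytic invariant bundles on $\Lambda\backslash(B\times V/\Delta)$. They are respectively uniformly expanded and contracted if and only if (T2) holds. Under (T1)--(T3), the flow is geometric and Anosov, with analytic distributions.
\end{lemma}

\begin{proof}
By (T1), $\rho$ is a homomorphism and $\dot\theta(\gamma)\sigma(s)=\sigma(\wt\gamma s)\rho(\wt\gamma)$. As $\rho$ and $\sigma(\s^0)$ preserve $V^\pm$, the first assertion follows.

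Suppose that $sb_0\in K$ and $g_t(sb_0)\in\gamma K$. Then $s$ and $s'=\wt\gamma^{-1}s\exp(-tL_0/2)$ lie in a compact set depending only on $K$. In the frames $\sigma(s)$ and $\sigma(s')$, the vertical derivative of the time $t$ map is
$$\sigma(s')^{-1}\dot\theta(\gamma)^{-1}\sigma(s)=e^{t\sigma(L_0)/2}\rho(\wt\gamma)^{-1}.$$
The relation between $\gamma$ and $t$ in (T2) is unchanged by $(\gamma,t)\mapsto(\gamma^{-1},-t)$. So (T2) gives the expansion and the contraction. Conversely, these give the bound of (T2) for $\rho(\wt\gamma)^{-1}$ on $V_{-1}$ when $t\geq0$, and on $V_1$ when $t\leq0$. Each of $V_{\pm1}$ generates the module $V$, and $\rho$ commutes with $\sigma$. So the bound holds on $V$.

The horizontal distribution is invariant, and on it the flow acts as $g_t$ does. Thus (T2) makes the flow Anosov with analytic distributions. By (T3), the vertical forms $\sigma(s)_*\omega_V$ are well defined and invariant. Adding the differential of the Liouville form of $B$, we obtain an invariant $2$-form whose kernel is the flow direction.
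\end{proof}

The suspensions in Theorem 1(i) and the geodesic flows clearly have smooth distributions and preserve such a $2$-form too. This proves the converse part of Theorem 1.

\section{Homogeneity}
\subsection{Killing fields}

Until the end of Section 6, $\phi_t$ satisfies the hypotheses of Theorem 2. When it is geometric, we also fix an invariant $2$-form $\omega$ with kernel $\R X$. Otherwise, all references to $\omega$ are to be ignored. Put $\Gamma=\pi_1(M)$, and let $P^\pm$ be the projections onto $E^\pm$. From an invariant connection $\nabla'$ we get another,
$$\nabla Y=P^+\nabla'(P^+Y)+P^-\nabla'(P^-Y)+d(\lambda(Y))\otimes X,$$
for which $X$ and $E^\pm$ are parallel. Automorphisms and Killing fields will be those of the structure $(X,E^+,E^-,\nabla,\omega)$.

This structure is rigid and of algebraic type, and its automorphism group has a dense orbit. Gromov's theorem ({\bf [Gr]}, see also {\bf [Be]}) then says that the open invariant set $\Omega\subset M$ of points at which the local Killing fields span the tangent space is dense.

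\begin{lemma}
Every germ of Killing field on $\wt M$ extends to a global one.
\end{lemma}

\begin{proof}
For a Killing field $Y$, put $A_Y=\mathcal L_Y-\nabla_Y$. The identities
$$\nabla_WY=-A_YW-{\rm Tor}(Y,W),\qquad\nabla_WA_Y=R(Y,W)$$
({\bf [KN]}, Ch.~VI) say that $(Y,A_Y)$ is parallel for a connection $D$ on $TM\oplus\End(TM)$, which is smooth on all of $M$. So a Killing field on a connected open set is determined by any of its germs, and the spaces of germs are finite dimensional. On $\Omega$ their dimension is locally constant, by local homogeneity. Hence the sheaf of Killing fields is locally constant on $\Omega$. It suffices to prove that it is so on $M$.

Every point has a smooth chart $U=U^+\times U^-$, a product of balls, in which the sets $U^+\times\{v\}$ are strong unstable plaques and the sets $\{u\}\times U^-$ are weak stable plaques. Choose a closed orbit in $\Omega$. Its weak unstable leaf $W^+$ and its weak stable leaf $W^-$ are dense, and they lie in $\Omega$.

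Let $Y$ be a Killing field on a connected open subset of $U$, and take $(u_0,v_0)\in W^+$ in its domain. Transport $(Y,A_Y)$ by $D$ along the segment from $(u_0,v_0)$ to $(u,v_0)$, and then along the segment to $(u,v)$. The first component of the result is a smooth vector field $Y'$ on $U$.

The set of points $(u,v)$ whose broken path lies in $\Omega$ is open. It is dense, since it contains $W^-\cap U$. Near such a point, $Y'$ is the Killing field obtained by continuing $Y$ along the path. So $Y'$ satisfies the Killing equations on a dense set, hence on $U$. It agrees with $Y$ near $(u_0,v_0)$, and therefore extends $Y$.
\end{proof}

Let $\g'$ be the Lie algebra of Killing fields of $\wt M$.

\begin{lemma}\label{span}
Let $\mathfrak k\subset\g'$ be a $\Gamma$-invariant subspace containing $X$. If $\mathfrak k$ spans the tangent space at one point of $\wt M$, it does so at every point.
\end{lemma}

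\begin{proof}
Consider the vector bundle $\mathcal K=\Gamma\backslash(\wt M\times\mathfrak k)$ over $M$, with the flow $(y,Y)\mapsto(\wt\phi_ty,Y)$. Killing fields commute with $X$, so the bundle maps
$${\rm ev}^\pm:\mathcal K\to E^\pm,\qquad(y,Y)\mapsto P^\pm Y(y)$$
commute with the flows. They are onto over a non-empty open set. Killing fields preserve the weak stable foliation, so in a foliation chart their transverse components are constant on plaques. The rank of ${\rm ev}^+$ is thus constant on weak stable leaves. These are dense, so ${\rm ev}^+$ is onto everywhere. The same holds for ${\rm ev}^-$.

By duality, $(E^+)^*$ and $(E^-)^*$ are invariant subbundles of $\mathcal K^*$. Since $M$ is compact, the norms that they inherit are equivalent to their own. In positive time, vectors of the first tend to zero and non-zero vectors of the second tend to infinity. So the two subbundles meet trivially, which means that $({\rm ev}^+,{\rm ev}^-)$ is onto.
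\end{proof}

\begin{lemma}
The automorphism group $G'$ of $\wt M$ has Lie algebra $\g'$ and is transitive. The adjoint representation maps the stabilizer $H'$ of any point $x$ isomorphically onto a real algebraic group. Moreover, $\Ad G'$ is open in a real algebraic group.
\end{lemma}

\begin{proof}
The exponential map of $\nabla$ is defined on a uniform neighbourhood of the zero section. The flow brings any vector of $E^+$ or $E^-$ into this neighbourhood. Hence the geodesics tangent to $E^+$, $E^-$ or $X$ are complete. On the bundle of frames adapted to the splitting, the standard horizontal fields of the basis vectors and a basis of the fundamental vertical fields thus form a parallelism by complete fields. Their flows generate a group which is transitive on each component and preserves the lift of every $Y\in\g'$. So the flow of $Y$ exists for a uniform time, and $Y$ is complete. Transitivity now follows from Lemma \ref{span}.

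An element of $H'$ is determined by its action on $T_x\wt M=\g'/\h'$, so $\Ad$ is injective on $H'$. Consider the automorphisms of $\g'$ which preserve $\h'$, preserve $X_x$, $E_x^\pm$ and $\omega_x$ on the quotient, and commute with the bilinear map $(Y,Y')\mapsto(\nabla_YY')(x)$. They form an algebraic group containing $\Ad H'$. Any of them integrates to the simply connected group with Lie algebra $\g'$, and preserves the stabilizer of $x$ in that group, which is connected. It thus induces a diffeomorphism $f$ of $\wt M$ fixing $x$. The pull-back of our structure by $f$ is $\g'$-invariant and agrees with the structure at $x$. So $f\in H'$, and $\Ad H'$ is algebraic. In particular $H'$, and hence $G'$, has finitely many components.

Now take $x$ over a closed orbit, so that $\gamma x=\wt\phi_Tx$ with $\gamma\in\Gamma$ and $T>0$. The stable and unstable subspaces of the automorphism $\Ad(\gamma^{-1}\wt\phi_T)$ consist of ad-nilpotent elements. Together with $\h'$ and the central element $X$, they span $\g'$. So $\ad\g'$ is spanned by algebraic Lie algebras, and is algebraic ({\bf [Bo]}, \S7). The last assertion follows.
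\end{proof}

\subsection{The orbit space}

Let $\OO$ be the space of orbits of $\wt\phi_t$.

\begin{lemma}\label{orbit}
After passing to a finite cover of $M$, we have $\OO=G/H$, where $G$ is a connected Lie group containing $\Gamma$, with the following properties.
\begin{itemize}
\item[(a)] $\wt M\to\OO$ is a principal $\R$-bundle. The bundles $E^\pm$ and the forms $d\lambda$ and $\omega$ descend to $\OO$, where they are $G$-invariant.
\item[(b)] $H$ is connected and acts faithfully on $\g/\h=E^+\oplus E^-$, and some element of $H$ acts without the eigenvalue $1$. Every subalgebra containing $\h$ is its own normalizer.
\item[(c)] $\g$ has trivial centre, $\Ad G$ is the identity component of the real points of a connected algebraic group $\mathbf G$, and $\Ad\Gamma$ is Zariski dense in $\mathbf G$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G_1\subset G'$ be the preimage of the Zariski closure of $\Ad\Gamma$. It contains $\Gamma$ and the central subgroup $\Phi=\{\wt\phi_t\}$. Take $x$ over a dense orbit. Then $G_1H'$ is dense in $G'$, so the semialgebraic set $\Ad G_1\cdot\Ad H'$ has interior points in $\Ad G'$. This set is an orbit of $G_1\times H'$, and $\g_1$ contains the centre of $\g'$. Hence $\g_1+\h'=\g'$. By Lemma \ref{span}, the identity component $G_2$ of $G_1$ is transitive. The group $\Ad(G_1\cap H')$ is algebraic, so $G_1/G_2$ is finite. We replace $\Gamma$ by $\Gamma\cap G_2$.

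The stabilizer $H_2$ of $x$ in $G_2$ is connected. It contains a conjugate of an element $\gamma^{-1}\wt\phi_T$ given by a closed orbit, which is hyperbolic on $\g_2/(\h_2+\R X)$. If $Y$ normalizes a subalgebra $\q\supset\h_2+\R X$, its class in $\g_2/\q$ is fixed by $H_2$, so $Y\in\q$. In particular $H_2\Phi$ is the identity component of a normalizer, and is closed. Also, the centre of $\g_2$ lies in $\h_2+\R X$, and so equals $\R X$. Thus $\Phi$ is closed.

No $\phi_t$ with $t\neq0$ is the identity. Hence $\Phi$ acts freely on the homogeneous space $\wt M$, and meets $\Gamma$ trivially. Put $G=G_2/\Phi$, and let $H\cong H_2$ be the image of $H_2$. Properties (a) and (b) follow. The centre of $\g$ lies in $\h$ and acts trivially on $\g/\h$, so it is zero. The rest of (c) holds because $\g$ is a subquotient of the $G_1$-module $\g'$.
\end{proof}

These properties persist under further finite covers. We identify $\g$ with the Lie algebra of $\mathbf G(\R)$, and we apply Zariski notions to $G$ through $\Ad$.

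\section{Reduction to two cases}
\subsection{Preparations}

Let $\q^\pm\subset\g$ be the preimages of $E^\pm$. They are subalgebras, since the weak distributions are integrable. Let $\n$ be the Lie algebra of the unipotent radical of $\mathbf G$, and $N\subset G$ the corresponding connected subgroup. It is normal, nilpotent and simply connected, and $\Ad$ is injective on it.

Call $g\in\mathbf G$ {\it regular} if the algebraic multiplicity of its eigenvalue $1$ has the least possible value $r_0$. This condition is Zariski open. Call $\gamma\in\Gamma\setminus\{1\}$ {\it periodic} if it fixes a point of $\OO$. In that case $\gamma y=\wt\phi_Ty$ for some $y$ and some $T\neq0$, and the derivative of $\gamma^{-1}$ at the fixed point is the linear return map of $\phi_T$. By homogeneity we obtain:
\begin{itemize}
\item[$(*)$] If $h\in H$ is conjugate in $G$ to a non-trivial element of $\Gamma$, then $h$ expands one of $E^+$, $E^-$ and contracts the other.
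\end{itemize}

\begin{lemma}\label{semigroup}
Let $\gamma$ be periodic. There is a Zariski dense semigroup $\Sigma\subset\Gamma$ of periodic elements which contains $\gamma^k$ for all large $k$.
\end{lemma}

\begin{proof}
By symmetry, assume that $\gamma$ contracts $E^+$ at a fixed point. The connected subgroup $Q^-$ with Lie algebra $\q^-$ is closed, by Lemma \ref{orbit}(b). The manifold $G/Q^-$ is the space of lifted weak stable leaves. So $\Gamma$ acts minimally on it, and $\gamma$ has an attracting fixed point $q$. Take a closed ball $D$ around $q$ in its basin, and put
$$\Sigma=\{\delta\in\Gamma\mid\delta D\subset{\rm int}\,D\}.$$
By Brouwer's theorem, each $\delta\in\Sigma$ preserves a leaf, and is therefore periodic. If $\delta q\in{\rm int}\,D$, then $\gamma^k$ and $\delta\gamma^k$ lie in $\Sigma$ for large $k$. By (Z1), $\delta$ lies in the Zariski closure of $\Sigma$. These $\delta$ generate $\Gamma$, by Lemma A of the appendix.
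\end{proof}

\begin{lemma}\label{fixed}
A regular element of $NH$ is conjugate by $N$ to an element of $H$.
\end{lemma}

\begin{proof}
By analyticity and Lemma \ref{orbit}(b), a dense set of elements of $H$ have no eigenvalue $1$ on $\g/\h$. For them, and so by continuity for all elements of $H$, the eigenvalue $1$ has multiplicity at least $r_0$ on $\h$. Thus a regular element of $H$ has no eigenvalue $1$ on $\g/\h$.

Let $(N_i)$ be the lower central series of $N$, and let $g=nh$ be regular, with $n\in N_i$ and $h\in H$. The characteristic polynomials of $\Ad g$ and $\Ad h$ agree, so $h$ is regular. Hence $\Ad h-1$ is invertible on $\n_i/(\n_i\cap\h)$. Choose $Y\in\n_i$ with $\log n+(\Ad h-1)Y\in\n_i\cap\h$. Then $\exp(-Y)\,g\exp Y\in N_{i+1}H$, and we conclude by induction.
\end{proof}

\subsection{The Levi subalgebra}

\begin{lemma}\label{dichotomy}
One of the following cases occurs.
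\begin{itemize}
\item[(A)] $G=NH$.
\item[(B)] $\g=(\s\oplus\fl')\ltimes\n$, where $\s$ is simple of real rank one, and $\fl'$ is reductive and contained in $\h$. An element $L_0\in\s$ as in Subsection 2.2 lies in $\h$, with positive eigenvalues on $E^+$ and negative ones on $E^-$. The projections of $\q^\pm$ and $\h$ to $\s$ are $\s^0\oplus\s^\pm$ and $\s^0$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{semigroup}, (Z3) and (Z1), some periodic $\gamma$ is regular and has loxodromic image in the semisimple quotient of $\mathbf G$. After changing the base point, and inverting $\gamma$ if necessary, we may assume that $\gamma\in H$ expands $E^+$. Let $\gamma_s$ be the semisimple part of $\Ad\gamma$, and $\exp(\ad L)$ its hyperbolic part. By $(*)$, the centralizer $\mathfrak z(L)$ of $L$ in $\g$ lies in $\h$.

Take a Levi subgroup containing $\gamma_s$, with Lie algebra $\fl$. In it take a maximal split torus whose Lie algebra $\fa$ contains $L$. No restricted root of $\fl$ vanishes on $L$, so $\gamma_s$ centralizes $\fa$. For small $Y\in\fa$, the semisimple element $\gamma_s\exp(\ad Y)$ has fixed space $\ker(\gamma_s-1)\cap\mathfrak z(Y)$. Regularity of $\gamma$ therefore gives
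$$\ker(\gamma_s-1)\subset\mathfrak z(\fa)\subset\mathfrak z(L)\subset\h.$$
The logarithm of the unipotent part of $\Ad\gamma$ lies in the first of these spaces. So $\Ad\gamma$ centralizes $\fa$.

Let $Z_\fa\subset H$ be the connected subgroup with Lie algebra $\mathfrak z(\fa)$. The centralizer of $\fa$ in $\mathbf G(\R)$ has finitely many components. Hence some power $\gamma^k$, $k>0$, is the product of an element of $Z_\fa$ and a central element of $G$. The latter lies in $H$, so it is trivial. Each element $w$ of the restricted Weyl group $W$ has a representative in $G$, which normalizes $Z_\fa$. Thus $w\gamma^kw^{-1}\in H$. Let $\mathcal C\subset\fa$ be the convex cone of elements whose eigenvalues are positive on $E^+$ and negative on $E^-$. By $(*)$,
\begin{equation}\label{weyl}
W\cdot L\subset\mathcal C\cup(-\mathcal C).
\end{equation}

If every restricted root space $\fl_\alpha$ lies in $\h$, then $\fl\subset\h$ and we are in case (A). Suppose that $\fl_\alpha\not\subset\h$. Then $\alpha$ is a weight of $\g/\h$, so it has a constant non-zero sign on $\mathcal C$. If also $\fl_{\alpha'}\not\subset\h$, then by \eqref{weyl} the product $\alpha\alpha'$ has the same sign on all Weyl chambers. This forces $\alpha'$ to be proportional to $\alpha$.

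So the spaces of the roots not proportional to $\alpha$ lie in $\h$. The subalgebra that they generate is normalized by $\fl_0$ and by the other root spaces, so it is an ideal of $\fl$. It does not contain the simple ideal $\s\supset\fl_\alpha$. Hence $\s$ has real rank one, and the complementary ideal $\fl'$ lies in $\h$.

Let $w$ be the reflection in $\alpha$. As $\alpha(wL)=-\alpha(L)$, we have $wL\in-\mathcal C$. So $L-wL\in\mathcal C\cap\s$, and we take for $L_0$ the appropriate positive multiple of this element. Then $\s^0\subset\h$ and $\s^0\oplus\s^\pm\subset\q^\pm$.

The subalgebra $\s^0\oplus\s^+$ is maximal in $\s$. If the projection of $\q^+$ were larger, $\q^+$ would project onto $\fl$. The trace of $\q^+$ on $\g/\q^+$ vanishes on $\q^+\cap\n$, so it would define a character of $\fl$, and would vanish on $L_0\in\s$. But the trace of $L_0$ on $\g/\q^+=E^-$ is negative. The same argument applies to $\q^-$, and the assertion on $\h$ follows.
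\end{proof}

\section{The fibration}
\subsection{The time change}

We treat the two cases together. Put $\QQ=G/NH$, and define a character of $H$ by $\chi(h)=-\log\det(h|_{E^+})$. It is trivial on $H\cap N$.

In case (A), $\chi$ extends to a surjective character $j:G\to\R$ which is trivial on $N$. We put $S=B=\R$ and $b_0=0$, and let $g_t$ be translation by $t$.

In case (B), $G$ acts on the symmetric space $\HH$ of $\s$, and $NH$ is the identity component of the stabilizer of the axis of $L_0$. The space $\QQ$ is simply connected, since $\OO$ is and the fibres of $\OO\to\QQ$ are connected. So $\QQ$ is the universal cover of the space of oriented geodesics. Its fibre product with $T^1\HH$ over that space is $B$. Thus $G$ acts on $B$, through a surjective homomorphism $j:G\to S$.

In both cases $\QQ$ is the orbit space of $g_t$, and $N\subset\ker j\subset NH$. We define a character $\tau$ of $NH$ by $j(h)b_0=g_{\tau(h)}b_0$.

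\begin{lemma}\label{positive}
There is $\varepsilon>0$ with the following property. If $\gamma y=\wt\phi_Ty$ with $\gamma\in\Gamma$ and $T>0$, and if $gH$ is the orbit of $y$, then $\tau(g^{-1}\gamma g)\geq\varepsilon T$.
\end{lemma}

\begin{proof}
The Anosov property gives $\chi(g^{-1}\gamma g)\geq\varepsilon_0T$ with a uniform $\varepsilon_0>0$. This settles case (A).

In case (B), $d\chi$ is a character of $\h/(\h\cap\n)=\s^0\oplus\fl'$ which vanishes on $\mathfrak m$. So $\chi=c\tau+\eta$, where $c>0$ and $d\eta$ comes from a character of $\fl'$, hence of $\g$. Since $\pi_1(H)\to\pi_1(G)$ is onto, $\eta$ extends to a character of $G$. Let $\ell$ denote translation length in $\HH$. We claim that
\begin{equation}\label{eta}
|\eta(\gamma)|\leq c\,\ell(\gamma)\quad\text{for every periodic }\gamma.
\end{equation}

Let $h\in H$ be conjugate to a periodic $\gamma$. The $H$-module $E^+$ has $\s^+$ as a quotient. So by $(*)$, $\chi(h)$ and $\tau(h)=\pm\ell(\gamma)$ are non-zero and have the same sign. Suppose that $\gamma$ is regular. The Weyl element $w$ of $\s$ normalizes $NH$ and changes the sign of $\tau$. Applying Lemma \ref{fixed} to $whw^{-1}$, we get a second conjugate $h'\in H$ of $\gamma$, with $\tau(h')=-\tau(h)$. Hence $-c\ell(\gamma)+\eta(\gamma)<0<c\ell(\gamma)+\eta(\gamma)$.

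For a general periodic $\gamma$, take a regular $\delta$ in the semigroup of Lemma \ref{semigroup}. For infinitely many $k>0$, the element $\gamma^k\delta$ is periodic and regular, and so
$$|k\eta(\gamma)+\eta(\delta)|\leq c\,\ell(\gamma^k\delta)\leq ck\,\ell(\gamma)+O(1).$$
This proves \eqref{eta}. For $h=g^{-1}\gamma g$ we have $\tau(h)=\ell(\gamma)$, since $\chi(h)>0$. Therefore $\varepsilon_0T\leq\chi(h)\leq2c\,\tau(h)$.
\end{proof}

Consider the fibre product $\widehat M=\OO\times_\QQ B$. The group $G$ acts on it diagonally, and commutes with the flow $\psi_t(p,b)=(p,g_tb)$.

\begin{lemma}
There is a $\Gamma$-equivariant diffeomorphism $\wt M\to\widehat M$ over $\OO$ under which $\psi_t$ is a smooth positive time change of $\wt\phi_t$.
\end{lemma}

\begin{proof}
The principal $\R$-bundle $B\to\QQ$ pulls back to $\wt M$ and descends to $M$, where it has a smooth section. This gives a $\Gamma$-equivariant map $F:\wt M\to B$ over $\QQ$. It sends $X$ to $f$ times the generator of $g_t$, for some $f\in C^\infty(M)$. By Lemma \ref{positive}, the mean of $f$ on every closed orbit is at least $\varepsilon$. The same then holds for every invariant probability. So $f_T=\frac1T\int_0^Tf\circ\phi_t\,dt$ is positive everywhere for large $T$.

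We have $f_T=f+Xu$ with $u\in C^\infty(M)$. Replacing $F(y)$ by $g_{u(y)}F(y)$, we may assume that $f>0$. Then $f$ is bounded below, so $F$ maps each orbit diffeomorphically onto an orbit of $g_t$. The required map is $y\mapsto(\text{orbit of }y,F(y))$.
\end{proof}

From now on we identify $\wt M$ with $\widehat M$, and we also write $\psi_t$ for the induced Anosov flow on $M$. The projection $F:\widehat M\to B$ is a $G$-equivariant fibration with fibre $N/(N\cap H)$. Lemma \ref{fixed} has the following consequence.
\begin{itemize}
\item[$(**)$] If $\gamma\in\Gamma$ is regular and $j(\gamma)b=g_tb$, then $\gamma y=\psi_ty$ for some $y\in F^{-1}(b)$.
\end{itemize}
Indeed, $\gamma$ fixes the image of $b$ in $\QQ$, and hence a point of $\OO$ above it.

\subsection{The base and the fibres}

Put $\Lambda=j(\Gamma)$ and $\Delta=\Gamma\cap\ker j$.

\begin{lemma}
$\Lambda$ is discrete in $S$.
\end{lemma}

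\begin{proof}
By Zariski density, the Lie algebra of the closure of $\Lambda$ is an ideal. So if $\Lambda$ is not discrete, it is dense. Assume this. For a neighbourhood $U$ of the identity in $S$, the set $\Gamma_U=\Gamma\cap j^{-1}(U)$ generates $\Gamma$, by Lemma A. By the Noetherian property, the Zariski closure of $\Gamma_U$ is independent of $U$ when $U$ is small. It is then stable under products, so it is a group, and it equals $\mathbf G$. By translation, $\Gamma\cap j^{-1}(U')$ is Zariski dense for every non-empty open $U'\subset S$. In particular, this set contains a regular element.

Let $t_0$ be the least period of $\psi_t$. Consider the set of $s\in S$ such that $sb=g_tb$ for some $b\in B$ and $0<t<t_0$. It has interior points. This is clear in case (A). In case (B), the conjugation map $S\times j(H)\to S$ is a submersion at $(1,\exp(-tL_0/2))$ for $t\neq0$. Now $(**)$ produces a closed orbit of period less than $t_0$, a contradiction.
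\end{proof}

After a finite cover, $\Lambda$ acts freely on $B$. This is automatic for $S=\R$ or $\wt{SL(2,\R)}$, and it follows from Selberg's lemma otherwise. Then $F$ induces a fibration $M\to\Lambda\backslash B$. So $\Lambda$ is cocompact, and $\Delta$ acts freely, properly and cocompactly on each fibre of $F$.

\begin{lemma}\label{fibre}
After a finite cover, $\Delta$ is a cocompact lattice in a connected subgroup $V\subset N$, which is normal in $G$ and acts simply transitively on each fibre of $F$.
\end{lemma}

\begin{proof}
Let $\mathbf V$ be the identity component of the Zariski closure of $\Ad\Delta$. It is normal in $\mathbf G$. Take a regular periodic $\gamma$, and write $j(\gamma)b=g_tb$ with $t\neq0$. If $\delta\in\Delta$ and $\gamma\delta$ is regular, then $\gamma\delta y=\psi_ty$ for some $y$, by $(**)$. The fixed points of $\psi_t$ in $M$ form finitely many orbits. So these elements $\gamma\delta$ fall into finitely many conjugacy classes of $\Gamma$.

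Their images in $\mathbf G$ include a Zariski dense subset of the irreducible variety $(\Ad\gamma)\mathbf V$. Hence the characteristic polynomial is constant on this variety. Regular periodic elements are Zariski dense, so it is constant on every coset of $\mathbf V$, and in particular on $\mathbf V$. Thus $\mathbf V$ is unipotent. Let $V\subset N$ be the corresponding connected subgroup. By Selberg's lemma in $\mathbf G/\mathbf V$, we may assume that $\Ad\Delta\subset\mathbf V$.

If $n\in N$ and $\Ad n$ preserves $\h$, then $\log n$ normalizes $\h$, and so lies in $\h$. This has two consequences. First, $N\cap H$ is connected, so the fibres of $F$ are contractible. Secondly, a central element $nh\in NH$ of $G$ lies in $H$, and is therefore trivial. Each element of $\Delta$ is the product of an element of $V$ and a central element belonging to $\ker j\subset NH$. So $\Delta\subset V$.

Being discrete and Zariski dense in the unipotent group $V$, the group $\Delta$ is cocompact in it ({\bf [Ra]}, Ch.~II). Hence $V$ acts properly on each fibre. It has no non-trivial compact subgroup, so it acts freely. The closed aspherical manifolds $\Delta\backslash V$ and $\Delta\backslash F^{-1}(b)$ have the same fundamental group, and thus the same dimension. So the orbits of $V$ are open in the connected fibre, and there is only one.
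\end{proof}

\section{Proof of Theorems 1 and 2}
\subsection{Case (A)}

Here $\OO=V$, and $G=VH$ acts on it by affine maps. The group $\Lambda$ is infinite cyclic. So $\psi_t$ is the suspension, with constant return time, of an affine Anosov map of $\Delta\backslash V$. Its linear part $A\in{\rm Aut}(\fv)$ is hyperbolic. The map therefore has a fixed point, and taking this point as origin makes it an automorphism. The forms $d\lambda$ and $\omega$ are $G$-invariant, so they are left-invariant on $V$ and fixed by $A$.

It remains to compare $\phi_t$ with $\psi_t$ (compare {\bf [F3]}). The restriction of $d\lambda$ to $\Delta\backslash V$ is exact. By Nomizu's theorem {\bf [No]}, left-invariant forms compute the cohomology of a nilmanifold, so this restriction lies in $d(\fv^*)$. As $A$ has no eigenvalue $1$ on this quotient of $\fv^*$, we get $d\lambda=0$. Nor does $A$ fix a non-zero class in $H^1(\Delta\backslash V,\R)\subset\fv^*$. So $H^1(M,\R)$ is spanned by $dF$, and $\lambda=c\,dF+du$ with $c>0$ and $u\in C^\infty(M)$. The map $(p,F)\mapsto(p,F+u/c)$ of $\widehat M=\OO\times\R$ then conjugates $\phi_t$ to $\psi_{t/c}$. This is alternative (i) of both theorems.

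\subsection{Case (B)}

If $V$ is trivial, then $\widehat M=B$, and $\psi_t$ is a locally symmetric geodesic flow. In this subsection we assume that $V$ is non-trivial. With $\mathfrak c=\h\cap\ker dj$, Lemmas \ref{dichotomy} and \ref{fibre} give
$$\g=\s\oplus\mathfrak c\oplus\fv,\qquad\h=\s^0\oplus\mathfrak c,\qquad\ker dj=\mathfrak c\oplus\fv.$$
Let $\iota:\wt S\to G$ integrate the inclusion of $\s$. Put $\sigma(s)=\Ad\iota(s)|_\fv$.

\begin{lemma}\label{linear}
$V$ is abelian, of even dimension at least four, and $\HH$ is real hyperbolic. The representation $\dot\theta$ of $\Lambda=\Gamma/\Delta$ on $V=\fv$ induced by $\Ad$ satisfies (T1), and $\rho$ takes its values in $\Ad H|_\fv$.
\end{lemma}

\begin{proof}
The kernel of $\ad L_0$ lies in $\h$, so $0$ is not a weight of $\fv$. By the representation theory of $\mathfrak{sl}_2$, all weights of $\fv$ are odd, and $\dim\fv$ is even. The weights of $[\fv,\fv]\subset\fv$ are even, so $[\fv,\fv]=0$. If $\HH$ were not real hyperbolic, $L_0/2$ would be the neutral element of an $\mathfrak{sl}_2$-triple for the long root. All weights would then be even, which is impossible.

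The image of the ideal $\mathfrak c\oplus\fv$ in $\End(\fv)$ is an $\s$-submodule. It is also the image of $\mathfrak c\subset\h$, so it preserves $\fv^-=\fv\cap\q^-$. By Lemma B of the appendix, $L_0$ acts trivially on it. Since $\s$ is simple, this image commutes with $\sigma$.

Every $g\in G$ can be written $\iota(s)cv$, with $v\in V$ and $c$ in the connected subgroup of $H$ with Lie algebra $\mathfrak c$. Then $s$ lifts $j(g)$, and $\sigma(s)^{-1}\Ad g|_\fv=\Ad c|_\fv$. Any other lift differs from $s$ by a central element which fixes $b_0$, and which $\iota$ therefore sends into $H$. This gives (T1) and the assertion on $\rho$.

If $\dim V=2$, then $\sigma(\s)=\mathfrak{sl}(V)$, so $\rho$ is scalar. As $\dot\theta$ preserves $\Delta$, we get $\rho=\pm1$. Then $\sigma(\Lambda)$ is a subgroup of $SL(\Delta)\cong SL(2,\Z)$ which is cocompact in $SL(2,\R)$. No such subgroup exists (this obstruction is also used in {\bf [F1]}).
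\end{proof}

This proves alternative (iii) of Theorem 2.

\begin{lemma}\label{split}
If $\phi_t$ is geometric, then $\psi_t$ is a twisted Tomter flow.
\end{lemma}

\begin{proof}
We have $\g/\h=(\s^+\oplus\s^-)\oplus\fv$. The first summand has even weights and the second has odd weights. Since $\omega$ is $L_0$-invariant, the two are orthogonal, and $\omega$ is non-degenerate on each. With Lemma \ref{linear}, this gives (T3).

Let $Y\in\h$ have odd weight. By parity, its action on $\g/\h$ kills $\fv$ and sends the first summand into $\fv$. For $u$ in the first summand and $v\in\fv$, we have $\omega(Yu,v)=-\omega(u,Yv)=0$. So $Y$ acts trivially, and $Y=0$ by Lemma \ref{orbit}(b).

Thus $\s+\h$ is the sum of the even weight spaces of $\g$, and is a subalgebra. Let $G_0\supset H$ be the corresponding connected subgroup, so that $G=VG_0$. The equivariant local diffeomorphism $G_0/H\to\QQ$ is a covering, hence a diffeomorphism. By Lemma \ref{fibre}, the map $(g_0H,v)\mapsto vg_0H$ identifies $\QQ\times V$ with $\OO$. Consequently $\widehat M=B\times V$, and
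$$\psi_t(b,v)=(g_tb,v),\qquad v_0g_0\cdot(b,v)=(j(g_0)b,\ v_0+\Ad(g_0)v).$$
So $M=\Lambda\backslash(B\times V/\Delta)$, for an affine action with linear part $\dot\theta$. By $G$-invariance, the bundles $\sigma(s)V^\pm$ lie in the weak unstable and weak stable bundles. They are invariant and transverse to the flow, so they are uniformly expanded and contracted. Lemma \ref{model} gives (T2).
\end{proof}

\subsection{The time change is canonical}

The next lemma gives alternative (ii) of both theorems and alternative (iii) of Theorem 1, and so completes their proofs. Its integration by parts is of the kind used in Lemma 4.1.2 of {\bf [F1]}.

\begin{lemma}
In case (B), suppose that $V$ is trivial or that $\phi_t$ is geometric. Then $\phi_t$ is a canonical perturbation of $\psi_{t/c}$ for some $c>0$.
\end{lemma}

\begin{proof}
We have $\OO=\QQ\times V$. By parity of the weights, the two factors are orthogonal for the $G$-invariant form $d\lambda$. Its restriction to each torus fibre is translation invariant and exact, so it vanishes. Hence $d\lambda$ comes from a closed $S$-invariant form on $\QQ$.

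Since $H^2(\s)=0$, this form is $\langle W,[\cdot,\cdot]\rangle$, where $\langle\,,\rangle$ is the Killing form. Here $W$ commutes with $L_0$, so $W\in\R L_0\oplus\mathfrak m$. Let $\beta$ be the pull-back to $M$ of the Liouville form of $\Lambda\backslash B$. The form $d\beta$ corresponds to a non-zero multiple of $L_0$. So for some $c\in\R$, the differential of $\xi=\lambda-c\beta$ corresponds to an element $W'\in\mathfrak m$.

Both $d\beta$ and $d\xi$ vanish on $\s^+\times\s^+$ and on $\s^-\times\s^-$. On $\s^+\times\s^-$ we have $d\xi=d\beta(J\cdot,\cdot)$, where $J$ is a real multiple of $(\ad L_0)^{-1}\ad W'$ acting on $\s^+$. This operator is semisimple with imaginary eigenvalues. So ${\rm tr}\,J=0$, and ${\rm tr}\,J^2<0$ unless $J=0$. Put $k=\dim\s^+$. If $k=1$, then $J=0$. If $k\geq2$, the identity $(d\beta+t\,d\xi)^k=\det(1+tJ)(d\beta)^k$ gives
$$(d\beta)^{k-1}\wedge d\xi=0,\qquad\binom k2(d\beta)^{k-2}\wedge(d\xi)^2=-\tfrac12({\rm tr}\,J^2)(d\beta)^k.$$
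A constant volume form on $V$ defines a closed form $\nu$ on $M$, because $\dot\theta$ preserves $\Delta$ and the orientation. (Put $\nu=1$ if $V$ is trivial.) Then ${\rm vol}=\beta\wedge(d\beta)^k\wedge\nu$ is a volume form. By Stokes' formula,
$$\int_M\beta\wedge(d\beta)^{k-2}\wedge(d\xi)^2\wedge\nu=\int_M\xi\wedge(d\beta)^{k-1}\wedge d\xi\wedge\nu=0.$$
So $J=0$ in all cases, and $\xi$ is closed.

Let $Y$ generate $\psi_t$. Then $\int_M\xi(Y)\,{\rm vol}=\int_M\xi\wedge(d\beta)^k\wedge\nu=0$. As $\lambda(Y)=c+\xi(Y)$ is positive, we get $c>0$. Finally,
$$X=\frac{Y}{\lambda(Y)}=\frac{Y/c}{1+\xi(Y/c)},$$
as required.
\end{proof}

\section{The case of dimension seven}
\subsection{Proof of Theorem 3(i)}

For a seven dimensional twisted Tomter flow, $2\dim\HH-1+\dim V=7$. The argument at the end of Lemma \ref{linear} excludes $\dim V=2$. So $\HH=\HH^2$ and $\dim V=4$. By (T1), $\sigma$ is ${\rm Sym}^3\R^2$ or $\R^2\oplus\R^2$.

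In the first case $\rho=\pm1$, so $\sigma(\Lambda)$ preserves $\Delta$. By Borel's density theorem, $\sigma(\s)$ is a rational subalgebra of $\End(V)$, for the rational structure given by $\Delta$. So the module
$$\s\otimes V={\rm Sym}^5\R^2\oplus{\rm Sym}^3\R^2\oplus\R^2$$
contains a $\Lambda$-invariant lattice for which the Casimir operator is rational. The three summands are its eigenspaces, with rational eigenvalues. Hence $\Lambda$ preserves a lattice in the standard module $\R^2$, which contradicts cocompactness as before.

Thus $V=M_2(\R)$, and $\sigma$ is left multiplication. Then $\rho$ consists of right multiplications by matrices of determinant $\pm1$, and a double cover removes the sign. \hfill$\square$

\medskip
For such data (T3) always holds. Indeed, take $L_0={\rm diag}(1,-1)$, and denote by $x_1,x_2$ the rows of $x\in M_2(\R)$. Then $\omega_V(x,x')=\det(x_1,x_2')-\det(x_1',x_2)$ is invariant under $\sigma(L_0)$ and under right multiplication by $SL(2,\R)$.

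\subsection{Proof of Theorem 3(ii)}

We start from Tomter's arithmetic data. Let $\Delta\subset M_2(\R)$ be an order in a quaternion division algebra over $\mathbb Q$ which splits over $\R$. Its elements of determinant one form a cocompact lattice in $SL(2,\R)$ ({\bf [MR]}, Theorem 8.1.2). Let $\Pi$ be a torsion-free subgroup of finite index. It is a surface group. Choose a surjective homomorphism $\mu:\Pi\to\Z$ and an element $u\in\Pi\setminus\{1\}$. For $m\geq1$, let $\Pi_m=\mu^{-1}(m\Z)$ act on the torus $M_2(\R)/\Delta$ by
$$\theta(\gamma)x=\gamma\,x\,u^{\mu(\gamma)/m}.$$
Take for $\Lambda$ the preimage of $\Pi_m$ in $\wt{SL(2,\R)}$. Conditions (T1) and (T3) hold.

Fix $o\in\HH^2$. By cocompactness of $\Pi$, there is $C_1$ such that $|\mu(\gamma)|\leq C_1(d(o,\gamma o)+1)$ on $\Pi$. If $g_tK$ meets $\gamma K$, then $d(o,\gamma o)\leq|t|+C'_K$, and so
$$\|u^{\mu(\gamma)/m}\|\leq C_K\exp\Bigl(\frac{C_1\ell(u)}{2m}|t|\Bigr).$$
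Thus (T2) holds as soon as $m>C_1\ell(u)$. By Lemma \ref{model}, we obtain a seven dimensional geometric Anosov flow with analytic distributions.

Each $\gamma\in\Pi_m\setminus\{1\}$ gives a closed orbit in the zero section. The logarithms of the moduli of its unstable eigenvalues are
$$\ell(\gamma),\qquad\frac{\ell(\gamma)}2+\frac{|\mu(\gamma)|\ell(u)}{2m},\qquad\frac{\ell(\gamma)}2-\frac{|\mu(\gamma)|\ell(u)}{2m}.$$
The ratio of the smallest to the largest is $\frac12$ if $\mu(\gamma)=0$, and is less than $\frac12$ otherwise. Both cases occur. This ratio is unchanged by finite covers and by $C^1$ orbit equivalences. For an algebraic flow generated by $Y$, the return map of an orbit of period $T$ is induced by $\Ad(\exp(-TY)k)$, where $k$ lies in a compact group centralizing $Y$. So the ratio is the same for all its closed orbits. This proves (ii). \hfill$\square$

\section*{Appendix}

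The first lemma was used in Subsections 4.1 and 5.2, and the second in Subsection 6.2.

\begin{lemA}
Let a group $\Gamma$ act by homeomorphisms on a connected space, with all orbits dense. If $U$ is an open neighbourhood of a point $q$, then $\{\delta\mid\delta q\in U\}$ generates $\Gamma$.
\end{lemA}

\begin{proof}
Let $\Gamma'$ be the subgroup generated by this set. If $\delta_1U\cap\delta_2U$ is not empty, it contains a point $\delta q$. Then $\delta_1^{-1}\delta$ and $\delta_2^{-1}\delta$ lie in $\Gamma'$, so $\delta_1\Gamma'=\delta_2\Gamma'$. The open sets $\delta\Gamma'U$, indexed by the cosets, are thus disjoint. They cover the space, so there is a single coset.
\end{proof}

\begin{lemB}
Let $V$ be a finite dimensional $\mathfrak{sl}_2$-module whose weights are all odd. A submodule of $\End(V)$ whose elements preserve $V^-$ is a trivial module.
\end{lemB}

\begin{proof}
Otherwise it contains an element $u\neq0$ of even weight $k\geq2$ which commutes with the raising operator $e$. Let $v\in V_m$. If $m<0<m+k$, then $uv\in V^+\cap V^-=0$. If $m>0$, then $v=e^iv'$ with $v'\in V_{-1}$, so $uv=e^iuv'=0$. If $m+k<0$, choose $i$ with $m+k+2i=1$. Then $e^iuv=ue^iv=0$ by the first case, and $e^i$ is injective on $V_{m+k}$. So $u=0$, a contradiction.
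\end{proof}

\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

{\bf [BBGR]} T. Barthelm\'e, C. Bonatti, A. Gogolev and F. Rodriguez Hertz, Anomalous Anosov flows revisited, {\it Proc. Lond. Math. Soc.} 122 (2021) 93--117.

{\bf [Be]} Y. Benoist, Orbites des structures rigides (d'apr\`es M. Gromov), in {\it Integrable systems and foliations}, Progr. Math. 145, Birkh\"auser, 1997.

{\bf [BFL1]} Y. Benoist, P. Foulon and F. Labourie, Flots d'Anosov \`a distributions de Liapounov diff\'erentiables. I, {\it Ann. Inst. H. Poincar\'e} 53 (1990) 395--412.

{\bf [BFL2]} Y. Benoist, P. Foulon and F. Labourie, Flots d'Anosov \`a distributions stable et instable diff\'erentiables, {\it J. Amer. Math. Soc.} 5 (1992) 33--74.

{\bf [BL]} Y. Benoist and F. Labourie, Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables, {\it Invent. Math.} 111 (1993) 285--308.

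{\bf [BM]} T. Barbot and C. Maquera, Algebraic Anosov actions of nilpotent Lie groups, arXiv:1207.0325.

{\bf [Bo]} A. Borel, {\it Linear algebraic groups}, 2nd ed., Springer, 1991.

{\bf [BQ]} Y. Benoist and J.-F. Quint, {\it Random walks on reductive groups}, Springer, 2016.

{\bf [F1]} Y. Fang, Geometric Anosov flows of dimension five with smooth distributions, arXiv:math/0503189.

{\bf [F2]} Y. Fang, Smooth rigidity of uniformly quasiconformal Anosov flows, arXiv:math/0503188.

{\bf [F3]} Y. Fang, A remark about hyperbolic infranilautomorphisms, {\it C. R. Acad. Sci. Paris, Ser. I} 336 (2003) 769--772.

{\bf [FH]} T. Fisher and B. Hasselblatt, {\it Hyperbolic flows}, European Math. Soc., 2019.

{\bf [Gh]} \'E. Ghys, Flots d'Anosov dont les feuilletages stables sont diff\'erentiables, {\it Ann. Sci. \'Ec. Norm. Sup.} 20 (1987) 251--270.

{\bf [Gr]} M. Gromov, Rigid transformations groups, in {\it G\'eom\'etrie diff\'erentielle}, Travaux en Cours 33, Hermann, 1988, 65--139.

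{\bf [KN]} S. Kobayashi and K. Nomizu, {\it Foundations of differential geometry}, vol. I, Interscience, 1963.

{\bf [Mo]} G. D. Mostow, Fully reducible subgroups of algebraic groups, {\it Amer. J. Math.} 78 (1956) 200--221.

{\bf [MR]} C. Maclachlan and A. W. Reid, {\it The arithmetic of hyperbolic 3-manifolds}, Springer, 2003.

{\bf [No]} K. Nomizu, On the cohomology of compact homogeneous spaces of nilpotent Lie groups, {\it Ann. of Math.} 59 (1954) 531--538.

{\bf [Pr]} G. Prasad, $\R$-regular elements in Zariski-dense subgroups, {\it Quart. J. Math. Oxford} 45 (1994) 541--545.

{\bf [Ra]} M. S. Raghunathan, {\it Discrete subgroups of Lie groups}, Springer, 1972.

{\bf [To]} P. Tomter, Anosov flows on infra-homogeneous spaces, {\it Proc. Sympos. Pure Math.} XIV (1970) 299--327.

{\bf [Z]} D. Zhang, Tomter's example revisited, arXiv:2608.11097.

}
\end{document}
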